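\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oD}{\overline{\Delta}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Sharp deviations of the increment of the argument]{Rate of normal approximation and sharp deviations of the increment of the argument for the Gaussian entire function.}
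\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Buckley and Sodin proved that the increment of the argument of the Gaussian entire function along a curve, dilated by a large factor $R$, is asymptotically normal. We find the asymptotics of the logarithm of its moment generating function. This yields the optimal rate $R^{-1/2}$ in their theorem, and the logarithmic asymptotics of the probability of every deviation of size between $\sqrt R$ and $R^2$. In particular we obtain the Jancovici--Lebowitz--Manificat law in this range, with sharp constants, for the number of zeroes in any Lipschitz domain.
\end{abstract}
\maketitle

Throughout this paper $f$ is the Gaussian entire function
\[
 f(z)=\sum_{n=0}^\infty\zeta_n\frac{z^n}{\sqrt{n!}},
\]
whose coefficients $\zeta_n$ are independent standard complex Gaussians. Its zeroes form a point process of intensity $1/\pi$, and the law of this process is preserved by rigid motions. Buckley and Sodin \cite{BS} studied the increment of the argument of $f(Rz)$ along a fixed curve. They found the asymptotics of its variance as $R\to\infty$ and proved a central limit theorem. Their theorem gives neither a rate of convergence nor information about the tails, and our purpose is to supply both.

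\begin{defn}
A \emph{graph} is a compact oriented arc which, after a rotation, is the graph of a Lipschitz function traversed from left to right. A \emph{curve} is a simple oriented arc or loop made up of finitely many graphs. An \emph{$\R$-chain} is a finite formal sum $\Gamma=\sum_ia_i\Gamma_i$ of curves with real coefficients. It is \emph{non-overlapping} if $\cH^1(\Gamma_i\cap\Gamma_j)=0$ for $i\ne j$, where $\cH^1$ denotes length.
\end{defn}

This class contains the $\mathcal C^1$ curves of \cite{BS}. We may always assume that the $\Gamma_i$ are graphs.

\begin{defn}
For a curve $\Gamma$, let $\Delta_R(\Gamma)$ be the increment of the argument of $f(Rz)$ along $\Gamma$. We extend $\Delta_R$ to $\R$-chains by linearity, and put $\oD_R=\Delta_R(\Gamma)-\E[\Delta_R(\Gamma)]$.
\end{defn}

\begin{defn}
The \emph{multiplicity} of $\Gamma=\sum_ia_i\Gamma_i$ is the function $\theta=\theta_\Gamma=|\sum_ia_i\mathbf 1_{\Gamma_i}\tau_i|$, where $\tau_i$ is the unit tangent to $\Gamma_i$. It is defined $\cH^1$-almost everywhere. The chain is \emph{non-zero} if $\int\theta\,d\cH^1>0$.
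\end{defn}

The signed length $\mathcal L(\Gamma,\Gamma)$ of \cite{BS} equals $\int\theta^2\,d\cH^1$. Thus \cite[Theorem 1]{BS} says that, for a non-zero chain of $\mathcal C^1$ curves,
\begin{equation}\label{eq:BS}
 \var\Delta_R(\Gamma)\sim\frac{\sqrt\pi}2\zeta\Big(\frac32\Big)R\int\theta^2\,d\cH^1,
\end{equation}
and that $Z_R=\oD_R/\sqrt{\var\Delta_R(\Gamma)}$ converges in law to a standard real Gaussian $\cN$. Our main result shows that the signed length is the quadratic term of a non-linear functional of $\theta$, which governs much larger fluctuations.

\begin{thm}\label{thm:main}
There is an even convex function $\Lambda\colon\R\to[0,\infty)$, analytic near the origin and satisfying
\begin{equation}\label{eq:Lambda}
 \Lambda(\lambda)=\frac{\sqrt\pi}4\zeta\Big(\frac32\Big)\lambda^2+O(\lambda^4)\quad(\lambda\to0),\qquad
 \Lambda(\lambda)\sim\frac{2\sqrt\pi}3|\lambda|^{3/2}\quad(|\lambda|\to\infty),
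\end{equation}
with the following properties. Let $\Gamma$ be a non-zero $\R$-chain, put
\[
 \Phi(\lambda)=\int\Lambda(\lambda\theta)\,d\cH^1,\qquad\Phi^*(x)=\sup_{\lambda\in\R}\big(\lambda x-\Phi(\lambda)\big),
\]
and let $R\to\infty$.
\begin{enumerate}
\item On a complex disc about the origin, independent of $R\ge1$, the function $\E[e^{\lambda\oD_R}]$ has no zeroes and $R^{-1}\log\E[e^{\lambda\oD_R}]\to\Phi(\lambda)$ uniformly. The asymptotic \eqref{eq:BS} holds, the $n$-th cumulant of $\oD_R$ has modulus at most $n!\,C^nR$, and for large $R$
\begin{gather}
 \sup_{x\in\R}\big|\Pro[Z_R\le x]-\Pro[\cN\le x]\big|\le\frac C{\sqrt R},\label{eq:BE}\\
 \Big|\log\frac{\Pro[\pm Z_R\ge x]}{\Pro[\cN\ge x]}\Big|\le C\,\frac{1+x^3}{\sqrt R},\qquad0\le x\le c\sqrt R.\label{eq:Cramer}
\end{gather}
The constants $c,C>0$ depend only on $\Gamma$.
\item Let $\lambda=\lambda(R)\neq0$ be real. If $\lambda=O(1)$, or if $\Gamma$ is non-overlapping and $\lambda=o(R^2)$, then
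\[
 \log\E[e^{\lambda\oD_R}]\sim R\,\Phi(\lambda).
\]
\item Let $t=t(R)$ satisfy $t/\sqrt R\to\infty$. If $t=O(R)$, or if $\Gamma$ is non-overlapping and $t=o(R^2)$, then
\[
 \log\Pro[\pm\oD_R\ge t]\sim-R\,\Phi^*(t/R).
\]
\end{enumerate}
\end{thm}

The two asymptotics in \eqref{eq:Lambda} give
\begin{equation}\label{eq:rate}
 \Phi^*(x)\sim\frac{x^2}{\sqrt\pi\,\zeta(\frac32)\int\theta^2\,d\cH^1}\quad(x\to0),\qquad
 \Phi^*(x)\sim\frac{x^3}{3\pi\big(\int\theta^{3/2}\,d\cH^1\big)^2}\quad(x\to\infty).
\end{equation}
So deviations much smaller than $R$ see the $L^2$ norm of the multiplicity, and deviations much larger than $R$ see its $L^{3/2}$ norm. We do not have a closed formula for $\Lambda$, and we make no claim for overlapping chains when $t/R\to\infty$.

The main special case is the boundary of a bounded Lipschitz domain $G$, of area $|G|$ and perimeter $P$. Here $\Delta_R(\partial G)=2\pi n_R(G)$, where $n_R(G)$ counts the zeroes of $f$ in $RG$. Writing $\Lambda^*$ for the Legendre transform of $\Lambda$, we get
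\begin{equation}\label{eq:JLM}
 -\log\Pro\Big[\pm\Big(n_R(G)-\frac{|G|R^2}\pi\Big)\ge s\Big]\sim
 \begin{cases}
 \dfrac{4\pi^{3/2}}{\zeta(3/2)}\,\dfrac{s^2}{PR},&\sqrt R\ll s\ll R,\\[3mm]
 PR\,\Lambda^*\Big(\dfrac{2\pi s}{PR}\Big),&s\simeq R,\\[3mm]
 \dfrac{8\pi^2}3\,\dfrac{s^3}{(PR)^2},&R\ll s\ll R^2.
 \end{cases}
\end{equation}
This case also shows that the theorem is sharp in two respects. Since $n_R(G)\ge0$, we cannot replace $o(R^2)$ by $O(R^2)$ in (iii). Since $n_R(G)$ is an integer with variance $O(R)$, its law has an atom of mass at least $cR^{-1/2}$, and so the rate in \eqref{eq:BE} cannot be improved.

The exponents in \eqref{eq:JLM} were discovered for Coulomb systems by Jancovici, Lebowitz and Manificat \cite{JLM}. For the zeroes of $f$ in a disc and $s=R^\alpha$, Nazarov, Sodin and Volberg \cite{NSV} determined the left-hand side of \eqref{eq:JLM} up to a factor $R^{o(1)}$. Krishnapur \cite{Kr} had earlier proved a lower bound on the probability for $1<\alpha<2$. Ghosh and Nishry \cite{GN} found the sharp constant for the disc when $4/3<\alpha\le2$, and their lower bound extends to $\alpha>1$. To our knowledge \eqref{eq:JLM} is new for the disc when $1/2<\alpha\le4/3$, and new in the whole range for general domains. Tsirelson \cite{Ts} proved moderate deviations for linear statistics with smooth test functions, leaving sharp boundaries aside. Precise deviations are also known for some determinantal processes; see Fenzl and Lambert \cite{FL} and Ai, Fang and Hou \cite{AFH}.

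On the scale of typical fluctuations, Nazarov and Sodin \cite{NS} proved asymptotic normality of the number of zeroes in very general sets. Sodin, Wennman and Yakir \cite{SWY} extended the variance asymptotic to other point processes and to weakly Ahlfors regular curves, a wider class than ours. We have not found \eqref{eq:BE} or \eqref{eq:Cramer} in the literature, even for a circle.

Let us describe the proof. We write $f$ as an integral of white noise, and localise the noise at every dyadic scale. Passing from the scale $2^{k-1}$ to $2^k$ produces an error of size $e^{-c4^k}$, while a square of side $2^k$ contains only $O(2^k)$ unit arcs of the curve. This disparity lets us approximate $\oD_R$ by a sum of independent variables, and it makes a cluster expansion converge. The localisation is related to the almost independence of \cite{NSV} and the splitting of \cite{Ts}, and the expansion follows Koteck\'y and Preiss \cite{KP} and Dobrushin \cite{Do}. Large $\lambda$ needs a different argument, in which we compare the increment with integrals of $\log|f|$ over segments parallel to the curve. The upper bound then comes from negative moments and a covariance determinant, a device used for hole probabilities by Buckley, Nishry, Peled and Sodin \cite{BNPS}. The lower bound comes from a Gaussian change of measure.

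As for notation, $D(a,r)$ is a closed disc and $m$ is Lebesgue measure on the plane. The letters $c,C$ denote positive constants that may change from line to line, and $\log^\pm x=\max(\pm\log x,0)$. We write $a\sim b$ if $a/b\to1$, $a\ll b$ if $a/b\to0$, and $a\simeq b$ if $c\le a/b\le C$.

\section{Preliminary lemmas}
In this section constants are absolute, unless we say otherwise.

\subsection{Invariance and white noise}
For an entire function $g\not\equiv0$ and a chain $\Gamma$ that avoids its zeroes, put
\[
 \wh g(z)=g(z)e^{-|z|^2/2},\qquad V_g(z)=\frac{g'(z)}{g(z)}-\bar z,\qquad X(g,\Gamma)=\im\int_\Gamma V_g\,dz.
\]
We abbreviate $V=V_f$ and $X(\Gamma)=X(f,\Gamma)$. Since $V_g=(\partial_x-i\partial_y)\log|\wh g|$, the number $X(g,\Gamma)$ is the flux of $\nabla\log|\wh g|$ across $\Gamma$ from left to right.

The map $g\mapsto g(z+w)e^{-z\bar w-|w|^2/2}$ translates $|\wh g|$ and $V_g$ by $w$. It is unitary on the Fock space of entire functions with $\|g\|^2=\frac1\pi\int|\wh g|^2\,dm<\infty$, and it preserves the law of $f$. Rotations also preserve the norm and the law. Hence $V$ is stationary, and the law of $X(\Gamma)$ does not change when $\Gamma$ is translated or rotated. The variable $V(0)=\zeta_1/\zeta_0$ is integrable with mean zero, so
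\[
 \oD_R=X(R\Gamma).
\]

Let $\mathcal W$ be complex white noise on the plane. For a Borel set $A$ define the Gaussian entire function
\[
 f_A(z)=\frac1{\sqrt\pi}\int_Ae^{z\bar w-|w|^2/2}\,d\mathcal W(w).
\]
The covariance of $f_\C$ is $e^{z\bar z'}$, so we take $f=f_\C$. Disjoint sets give independent functions, and the map above sends $f_A$ to a copy of $f_{A-w}$. The covariance $\cK_A$ of $\wh f_A$ satisfies
\begin{equation}\label{eq:KA}
 |\cK_A(z,z')|\le\frac1\pi\int_Ae^{-(|z-w|^2+|z'-w|^2)/2}\,dm(w).
\end{equation}
On a straight line, $\cK_\C(z,z')$ equals $e^{-|z-z'|^2/2}$ up to conjugation by a unimodular function.

\begin{lemma}\label{lem:stable}
If $r\ge1$ and $A\supset D(z,r)$, then $\E|V(z)-V_{f_A}(z)|\le Ce^{-r^2/4}$.
\end{lemma}
\begin{proof}
We may take $z=0$. Let $g=f-f_A$. At the origin we have $\E|g|^2\le e^{-r^2}$, $\E|g'|^2\le(1+r^2)e^{-r^2}$, $\E|f_A|^2\ge\frac12$ and $\E|f_A'|^2\le1$. Since $|g|^{1/2}\le|f|^{1/2}+|f_A|^{1/2}$,
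\[
 \Big|\frac{f'}f-\frac{f_A'}{f_A}\Big|=\Big|\frac{g'}f-\frac{f_A'g}{ff_A}\Big|\le\frac{|g'|}{|f|}+2|f_A'||g|^{1/2}\big(|f|^{-3/2}+|f_A|^{-3/2}\big).
\]
A complex Gaussian has finite absolute moments of every order greater than $-2$. H\"older's inequality with exponents $5$ and $5/4$ therefore gives the result.
\end{proof}

A zero of $g$ on a graph $\gamma$ makes $\int_\gamma|V_g||dz|$ infinite. So almost surely neither $f$ nor the functions $f_A$ used below vanish on the curves along which we integrate them.

\subsection{Some exponential moments}
We first record a consequence of H\"older's inequality, of the kind used in \cite[Section 1]{Ts}.

\begin{lemma}\label{lem:compare}
Let $X,U$ be real random variables and $p\ge4|\lambda|>0$. Whenever the right-hand side is finite,
\[
 \big|\log\E[e^{\lambda X}]-\log\E[e^{\lambda U}]\big|\le\frac{4|\lambda|}p\Big(\log\E[e^{4|\lambda X|}]+\log\E[e^{p|X-U|}]\Big).
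\]
\end{lemma}
\begin{proof}
With $s=2|\lambda|/p$ we have $\lambda U\le(1-s)\lambda X+\frac s2\cdot2|\lambda X|+\frac s2\cdot p|X-U|$. H\"older's inequality and the bound $-\log\E[e^{\lambda X}]\le\frac12\log\E[e^{2|\lambda X|}]$ give
\[
 \log\E[e^{\lambda U}]-\log\E[e^{\lambda X}]\le s\log\E[e^{2|\lambda X|}]+\tfrac s2\log\E[e^{p|X-U|}].
\]
Now exchange $X$ and $U$, and use $\E[e^{2|\lambda U|}]^2\le\E[e^{4|\lambda X|}]\,\E[e^{p|X-U|}]$.
\end{proof}

A \emph{row} is a finite arithmetic progression in $\C$. The constant $\pi^2/6$ in the next lemma will produce the second constant in \eqref{eq:Lambda}.

\begin{lemma}\label{lem:rows}
There is a constant $K_0\ge3$ with the following property. Let $h\ge1$, and take finitely many rows at mutual distances at least $K_0h$, the $j$-th having $n_j$ points and spacing $d_j\in[1/h,1]$. Suppose that $A\supset D(z,K_0h)$ for every point $z$ of these rows. Then for $0<q<2$, summing over all these points,
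\[
 \log\E\exp\Big(q\sum_z\log^-|\wh f_A(z)|\Big)\le\sum_jn_j\Big(\frac{\pi^2}{6d_j^2}+\log(C_qh)\Big).
\]
\end{lemma}
\begin{proof}
On a row with $n$ points and spacing $d$, the covariance matrix of $\wh f$ is unitarily equivalent to the Toeplitz matrix $(e^{-(k-l)^2d^2/2})_{0\le k,l<n}$. By Poisson summation its symbol is
\[
 \sum_{k\in\Z}e^{-k^2d^2/2+ikt}=\frac{\sqrt{2\pi}}d\sum_{k\in\Z}e^{-(t+2\pi k)^2/(2d^2)}.
\]
So its eigenvalues lie in $[e^{-\pi^2h^2/2},4h]$. By Vandermonde's formula its determinant is
\[
 \prod_{0\le l<k<n}\big(1-e^{-(k-l)d^2}\big)\ge\exp\Big(n\int_0^\infty\log(1-e^{-td^2})\,dt\Big)=\exp\Big(-\frac{\pi^2n}{6d^2}\Big).
\]

Let $\Sigma_0$ be the block diagonal matrix formed by these covariance matrices, and let $\Sigma$ be the covariance matrix of all the values $\wh f_A(z)$. An entry of $\Sigma-\Sigma_0$ equals $-\cK_{\C\setminus A}(z,z')$ if $z,z'$ lie in the same row, and $\cK_A(z,z')$ otherwise. In both cases $|z-w|^2+|z'-w|^2\ge K_0^2h^2/2$ on the domain of integration in \eqref{eq:KA}. The entry therefore has modulus at most $2e^{-K_0^2h^2/8}e^{-|z-z'|^2/8}$. A unit disc contains at most $3h$ of the points, so for large $K_0$ Schur's test gives
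\[
 \|\Sigma-\Sigma_0\|\le Che^{-K_0^2h^2/8}\le\tfrac12e^{-\pi^2h^2/2}.
\]
Hence $\frac12\Sigma_0\le\Sigma\le5h$. As in \cite[Section 3.5]{BNPS}, we now bound the Gaussian density. With $n=\sum_j n_j$, the expectation in the lemma is at most
\[
 \frac1{\det\Sigma}\Big(\frac1\pi\int_\C\max(1,|\xi|^{-q})e^{-|\xi|^2/(5h)}\,dm(\xi)\Big)^n\le\frac{(C_qh)^n}{\det\Sigma_0}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:large}
Let $F_1,\dots,F_N$ be compact sets whose $1$-neighbourhoods are disjoint, and let $F$ be the union of these neighbourhoods. For every $A$ and $t\ge1$,
\[
 \log\E\exp\Big(t\sum_j\log^+\max_{F_j}|\wh f_A|\Big)\le Nt\log(et)+m(F).
\]
\end{lemma}
\begin{proof}
The sub-mean value property, after translating $z$ to the origin, gives
\begin{equation}\label{eq:submean}
 |\wh g(z)|^2\le\frac e\pi\int_{D(z,1)}|\wh g|^2\,dm.
\end{equation}
Since $t\log^+x\le t\log(et)+x^2/(2e)$, it suffices to bound $\E\exp(\frac1{2\pi}\int_F|\wh f_A|^2dm)$. The kernel $\cK_\C$ defines an orthogonal projection in $L^2(m/\pi)$, and it dominates $\cK_A$ as an operator. So the eigenvalues $\mu_n$ of $\cK_A$ on $L^2(F,m/\pi)$ lie in $[0,1]$, and their sum is at most $m(F)/\pi$. The expectation equals $\prod_n(1-\mu_n/2)^{-1}\le\exp\sum_n\mu_n$.
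\end{proof}

\subsection{The increment along a short arc}
For $h\ge1$ put
\[
 B_h(g,a)=h^2+\log^+\max_{D(a,7h)}|\wh g|+\log^-\max_{D(a,h)}|\wh g|.
\]
The next estimate is classical; compare \cite[Lemma 9]{NSV}.

\begin{lemma}\label{lem:arc}
If $\gamma\subset D(a,h)$ is a graph that avoids the zeroes of $g$, then $|X(g,\gamma)|\le CB_h(g,a)$.
\end{lemma}
\begin{proof}
We may assume that $a=0$ and that $\gamma$ is a graph over the real axis. Then $\im\int_\gamma\bar z\,dz=\int_\gamma(d(xy)-2y\,dx)=O(h^2)$. Also, the argument of a linear function changes by at most $2\pi$ along $\gamma$, because some vertical ray from its zero misses $\gamma$.

Let $z_0$ maximise $|g|$ on $D(0,h)$, let $M=\max_{D(0,7h)}|g|$, and put $\beta=\log(M/|g(z_0)|)\le CB_h(g,0)$. By Jensen's formula $g$ has at most $\beta/\log2$ zeroes in $D(z_0,3h)$. The Blaschke product $b$ of this disc with these zeroes thus contributes $O(\beta)$ to the increment of the argument. The function $\log(M/|g/b|)$ is non-negative and harmonic inside the disc, and is at most $\beta$ at $z_0$. By Harnack's inequality its gradient is $O(\beta/h)$ on $D(z_0,2h)\supset\gamma$. So $g/b$ also contributes $O(\beta)$.
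\end{proof}

\begin{lemma}\label{lem:crude}
Let $h\ge1$ and $K_1=K_0+20$. Suppose that no disc of radius $h$ contains more than $n$ of the points $a_1,\dots,a_N$, and that $A\supset\bigcup_jD(a_j,K_1h)$. Then
\[
 \log\E\exp\Big(\frac{ch^2}n\sum_jB_h(f_A,a_j)\Big)\le CNh^4.
\]
\end{lemma}
\begin{proof}
Divide the points into at most $Cn$ classes, in each of which the mutual distances are at least $K_1h$. To $a_j$ attach the row $a_j+k/h$, $0\le k<\lceil h^2\rceil$. Then $h^2\log^-\max_{D(a_j,h)}|\wh f_A|$ is at most the sum of $\log^-|\wh f_A|$ over this row. Apply Lemma~\ref{lem:rows} with $q=1$, Lemma~\ref{lem:large} with $t=h^2$, and Cauchy--Schwarz. For a class of $N'$ points we get $\log\E\exp(\frac12h^2\sum B_h(f_A,a_j))\le CN'h^4$. H\"older's inequality over the classes finishes the proof.
\end{proof}

\subsection{Flat arcs}
The length of a subarc of a graph is comparable to the distance between its ends. So the part of a dilated graph in a disc of radius $r$ lies in a subarc of length $O(r)$. We use this without comment.

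\begin{lemma}\label{lem:flat}
Let $\beta_i$ be finitely many graphs whose pairwise intersections have length zero. Fix $0<\eta\le1$, $K\ge1$ and an integer $L\ge K$. Cut each $T\beta_i$ into consecutive unit arcs, the last one possibly shorter. For all large $T$ we can select arcs $\gamma_j\colon[0,L]\to\C$, each made of $L$ consecutive unit arcs and parameterised by length, and segments $\sigma_j(s)=\gamma_j(0)+se_j$, $0\le s\le L$, such that:
\begin{itemize}
\item $e_j$ is a value of $\gamma_j'$, and $\int_0^L|\gamma_j'-e_j|\,ds\le\eta$, so that $|\gamma_j-\sigma_j|\le\eta$;
\item the segments $\sigma_j$ are at mutual distances at least $K$;
\item at most $CKT/L$ unit arcs are left over.
\end{itemize}
Here $C$ depends only on upper bounds for the total length and the Lipschitz constants of the $\beta_i$.
\end{lemma}
\begin{proof}
Along each $T\beta_i$, alternately take $L$ unit arcs and skip $\lceil CK\rceil$, so that the arcs taken are at least $K+2$ apart. Discard those that come within $K+2$ of another graph $T\beta_{i'}$. They lie in the $(K+L+2)$-neighbourhood of that graph. Since $\cH^1(\beta_i\cap\beta_{i'})=0$, their total length is $o(T)$.

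For each remaining arc choose $e_j=\gamma_j'(s_j)$ with
\[
 \int_0^L|\gamma_j'-e_j|\,ds\le\frac1L\int_0^L\!\!\int_0^L|\gamma_j'(s)-\gamma_j'(s')|\,ds\,ds'.
\]
Parameterise $\beta_i$ by length and extend $\beta_i'$ by zero. The right-hand sides add up to at most $2T\sum_i\sup_{|t|\le L/T}\|\beta_i'(\cdot+t)-\beta_i'\|_{L^1}=o(T)$. So only $o(T)$ arcs violate the first condition, and we discard them too.
\end{proof}

\section{Localisation}\label{sec:loc}
We call a chain \emph{$M$-tame of size $N$} if it is written as $\sum_ic_i\gamma_i$ with at most $N$ terms, where $|c_i|\le M$, the $\gamma_i$ are graphs of length at most $1$, and every disc of radius $r\ge1$ meets at most $Mr$ of them. For a fixed chain $\Gamma$ there is an $M$ such that $R\Gamma$ is $M$-tame of size $MR$ for all $R\ge1$. In this section $\Gamma$ is $M$-tame of size $N$, and constants depend only on $M$.

\subsection{Definition of the local variables}
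Let $\phi(x+iy)=(1-|x|)_+(1-|y|)_+$. The functions $\phi_a=\phi(\cdot-a)$, $a\in\Z^2$, form a partition of unity. Put
\[
 X_a(g,\Gamma)=\im\int_\Gamma\phi_aV_g\,dz,\qquad X_a=X_a(\Gamma)=X_a(f,\Gamma).
\]
These vanish unless $a$ belongs to the set $S$ of lattice points within distance $2$ of some $\gamma_i$. We have $\#S\le CN$, and $\#(S\cap D(z,r))\le Cr$ for $r\ge1$. At most $2M$ arcs contribute to $X_a$, and they lie in $D(a,3)$. Integrating by parts along each of them, and applying Lemma~\ref{lem:arc} to its subarcs, we get
\begin{equation}\label{eq:XaB}
 |X_a(g,\Gamma)|\le CB_h(g,a)\qquad\text{for every }h\ge3.
\end{equation}

A \emph{square of generation $k\ge3$} is a half-open dyadic square $Q$ of side $2^k$ that meets $S$. Let $Q^*$ be the concentric half-open square of side $3\cdot2^k$. Each generation splits into nine \emph{classes}, in each of which the squares $Q^*$ are disjoint. For $a\in S\cap Q$ put $X_a^k=X_a(f_{Q^*},\Gamma)$, and define
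\[
 X^k(\Gamma)=\sum_{a\in S}X_a^k,\qquad W_Q=\sum_{a\in S\cap Q}|X_a^k|,\qquad Z_Q=\sum_{a\in S\cap Q}|X_a^k-X_a^{k-1}|\quad(k\ge4).
\]
Note that $X^k(\Gamma)$ is linear in $\Gamma$, and that $W_Q$ and $Z_Q$ depend only on the noise in $Q^*$.

\subsection{Quantifying the approximation}
Since $Q^*\supset D(a,2^k)$, Lemma~\ref{lem:stable} gives
\begin{equation}\label{eq:L1}
 \E|X_a-X_a^k|\le Ce^{-c4^k}.
\end{equation}
For $p\ge1$, we apply \eqref{eq:XaB} and Lemma~\ref{lem:crude} with $h$ a large multiple of $p$ and $n=Ch$. This yields
\begin{align}
 \log\E[e^{p|X(\Gamma)|}]&\le Cp^4N,\label{eq:apriori}\\
 \log\E[e^{pW_Q}]&\le Cp^42^k\qquad\text{if }p\le c2^k.\label{eq:WQ}
\end{align}
The variable $Z_Q$ is at most the sum of $W_Q$ and the variables $W_{Q'}$ of the children of $Q$. So it also satisfies \eqref{eq:WQ}, with other constants. Since $e^x-1\le\sqrt x\,e^x$ for $x\ge0$, every non-negative random variable $Y$ satisfies
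\begin{equation}\label{eq:interp}
 \E[e^Y]-1\le\big(\E[Y]\,\E[e^{2Y}]\big)^{1/2}.
\end{equation}
We take $Y=k^3Z_Q$, use \eqref{eq:L1}, and note that $k^{12}2^k=o(4^k)$. For all large $k$ we obtain the key estimate
\begin{equation}\label{eq:key}
 \E[e^{k^3Z_Q}]\le1+e^{-c4^k}.
\end{equation}

\begin{lemma}\label{lem:loc}
If $p\ge1$ and $k\ge k(p,M)$, then $\log\E\exp\big(p\sum_a|X_a-X_a^k|\big)\le N$.
\end{lemma}
\begin{proof}
By \eqref{eq:L1}, $X_a^l\to X_a$ almost surely. So the sum in the lemma is at most the sum of $Z_Q$ over all squares of generations $l>k$. Take $k\ge\max(p,9)$. We apply H\"older's inequality with exponent $l^2$ for each class of generation $l$, which is allowed since $\sum_{l>k}9/l^2\le1$. Within a class the $Z_Q$ are independent. As $pl^2\le l^3$, \eqref{eq:key} bounds the logarithm by $\#S\sum_{l>k}e^{-c4^l}$, which is at most $N$ for large $k$.
\end{proof}

\begin{lemma}\label{lem:small}
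For every $p\ge1$ there is $\delta=\delta(p,M)>0$ such that, if $\sum_a\E|X_a|\le\delta N$, then $\log\E[e^{p|X(\Gamma)|}]\le N$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:loc} and Cauchy--Schwarz, it suffices to show that $\log\E\exp(2p\sum_QW_Q)\le N$, where $Q$ runs over one large generation $k$. We use H\"older's inequality over the nine classes, and then \eqref{eq:interp}, \eqref{eq:WQ} and \eqref{eq:L1}. The logarithm is at most
\[
 \sum_Q\big(\E[e^{18pW_Q}]-1\big)\le e^{Cp^42^k}\Big(\#S\sum_Q\E[W_Q]\Big)^{1/2}\le Ce^{Cp^42^k}\big(\delta+e^{-c4^k}\big)^{1/2}N.
\]
Choose first $k$ large and then $\delta$ small.
\end{proof}

\section{The limit for fixed real $\lambda$}\label{sec:fixed}
Fix a chain $\Gamma=\sum_ia_i\Gamma_i$. For $R,L\ge1$ put
\[
 \Phi_R(\lambda)=\frac1R\log\E[e^{\lambda X(R\Gamma)}],\qquad\Lambda_L(\lambda)=\frac1L\log\E[e^{\lambda X([0,L])}].
\]
The functions $\Lambda_L$ are convex and non-negative, and vanish at $0$. They are even, since a half-turn reverses a segment. By \eqref{eq:apriori} they are bounded, and hence Lipschitz, on bounded intervals, uniformly in $L$.

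\begin{lemma}\label{lem:indep}
Given $\lambda_1\ge1$ there is $C=C(\Gamma,\lambda_1)$ with the following property. For $p\ge C$, for integers $L\ge L_0(p)$ and for $R\ge R_0(p,L)$, there is a sum $U=\sum_jU_j$ of at most $CR$ independent variables such that
\begin{equation}\label{eq:indep}
 \log\E[e^{p|X(R\Gamma)-U|}]\le CR,\qquad\log\E[e^{2\lambda_1|U_j|}]\le CL.
\end{equation}
Moreover, on $[-\lambda_1,\lambda_1]$ the function $\Psi(\lambda)=R^{-1}\log\E[e^{\lambda U}]$ is within $C/p$ of both $\Phi_R(\lambda)$ and $\int\Lambda_L(\lambda\theta)\,d\cH^1$.
\end{lemma}

Assume the lemma for the moment. It implies that
\[
 \lim_{L\to\infty}\limsup_{R\to\infty}\Big|\Phi_R(\lambda)-\int\Lambda_L(\lambda\theta)\,d\cH^1\Big|=0.
\]
For $\Gamma=[0,1]$ we have $\Phi_R=\Lambda_R$, so the limit $\Lambda=\lim_{R\to\infty}\Lambda_R$ exists. This is our definition of $\Lambda$. For a general chain, dominated convergence now gives
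\begin{equation}\label{eq:limit}
 \Phi_R(\lambda)\to\Phi(\lambda)\qquad\text{for every }\lambda\in\R.
\end{equation}
By convexity the convergence is locally uniform.

\subsection{Proof of Lemma~\ref{lem:indep}}
We first remove the overlaps. The tangents of two graphs agree up to sign almost everywhere on their intersection. So on the relatively open subset $\Gamma_i\setminus\bigcup_{i'<i}\Gamma_{i'}$ of $\Gamma_i$, the vector $\sum_la_l\mathbf 1_{\Gamma_l}\tau_l$ equals $\tau_i$ times a real function of modulus $\theta$. We approximate this function in $L^1$ by a step function, supported on finitely many disjoint compact arcs in that subset. Given $\eta\in(0,1]$, this produces a chain $\Gamma'$ with
\[
 \int\theta_{\Gamma-\Gamma'}\,d\cH^1\le\eta.
\]
It consists of disjoint subarcs of the $\Gamma_i$, oriented so that their coefficients lie in $(0,\sum_i|a_i|]$.

Apply Lemma~\ref{lem:flat} to these arcs with $T=R$. Let $\theta_j$ be the coefficient of $\gamma_j$ in $R\Gamma'$, and put $\Pi=\sum_j\theta_j\sigma_j$. The unit pieces of the $\sigma_j$ lie within distance $1$ of non-overlapping unit arcs of the graphs $R\Gamma_i$. Hence there is an $M$, \emph{depending only on $\Gamma$}, such that $R\Gamma$, $\Pi$ and $R\Gamma-\Pi$ are $M$-tame of size $MR$, and each $\theta_j\sigma_j$ is $M$-tame of size $L$.

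Take $k=k(2p,M)$ from Lemma~\ref{lem:loc}, and set $K=11\cdot2^k$ and $U_j=X^k(\theta_j\sigma_j)$. The variable $U_j$ depends only on the noise within distance $5\cdot2^k$ of $\sigma_j$. So the $U_j$ are independent, and Lemma~\ref{lem:loc} gives
\begin{equation}\label{eq:Uj}
 \log\E[e^{2p|X(\Pi)-U|}]\le MR,\qquad\log\E[e^{2p|X(\theta_j\sigma_j)-U_j|}]\le L.
\end{equation}

Next we compare $R\Gamma$ with $\Pi$. Since $V$ is stationary, every chain $\Gamma''$ satisfies
\[
 \sum_a\E|X_a(\Gamma'')|\le\E|V(0)|\int\theta_{\Gamma''}\,d\cH^1.
\]
We apply this to $R(\Gamma-\Gamma')$ and to the arcs left over in Lemma~\ref{lem:flat}. For the selected arcs, let $\omega(\eta)=\sup_{|z|\le\eta}\E|V(z)-V(0)|$. The variables $V(z)$ are uniformly integrable and $V$ is almost surely continuous at $0$, so $\omega(\eta)\to0$ as $\eta\to0$. We have
\[
 \sum_a\E|X_a(\gamma_j-\sigma_j)|\le\int_0^L\sum_a\E\big|(\phi_aV)(\gamma_j)\gamma_j'-(\phi_aV)(\sigma_j)e_j\big|\,ds\le CL(\eta+\omega(\eta)).
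\]
Altogether $\sum_a\E|X_a(R\Gamma-\Pi)|\le C(\eta+\omega(\eta)+K/L)R$. We choose $\eta$ so small and $L_0$ so large that $\eta+K/L\le1/p$ and Lemma~\ref{lem:small} gives
\[
 \log\E[e^{2p|X(R\Gamma-\Pi)|}]\le MR.
\]
Together with \eqref{eq:Uj}, \eqref{eq:apriori} and Cauchy--Schwarz, this proves \eqref{eq:indep}.

Finally let $|\lambda|\le\lambda_1$. Lemma~\ref{lem:compare} and \eqref{eq:apriori} show that $|\Psi(\lambda)-\Phi_R(\lambda)|\le C/p$. They also show that
\[
 \big|\log\E[e^{\lambda U_j}]-L\Lambda_L(\lambda\theta_j)\big|\le CL/p.
\]
There are at most $CR/L$ segments. By independence, $\Psi(\lambda)$ is within $C/p$ of $\frac LR\sum_j\Lambda_L(\lambda\theta_j)$. Since the $\Lambda_L$ are uniformly Lipschitz on bounded intervals, this sum is within $C(\eta+K/L)\le C/p$ of $\int\Lambda_L(\lambda\theta)\,d\cH^1$.\qed

\section{Asymptotic normality}\label{sec:normal}
Part (i) of Theorem~\ref{thm:main} rests on the following lemma.

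\begin{lemma}\label{lem:cluster}
For every $M$ there are $\lambda_0,C>0$ with the following property. If $\Gamma$ is $M$-tame of size $N$, then $\E[e^{\lambda X(\Gamma)}]$ has no zeroes in the complex disc $|\lambda|<\lambda_0$. The branch of its logarithm that vanishes at $0$ has modulus at most $CN$ there.
\end{lemma}

We deduce (i) first. By the lemma, the functions $\Phi_R$ are analytic and uniformly bounded on a fixed disc. By \eqref{eq:limit} and Vitali's theorem they converge uniformly on smaller discs. Taking $\Gamma=[0,1]$ shows that $\Lambda$ is analytic near $0$, and the theorem of Buckley and Sodin for this segment gives $\Lambda''(0)=\frac{\sqrt\pi}2\zeta(\frac32)$. Since $\Lambda$ is even, this proves the first half of \eqref{eq:Lambda}. For a general chain the limit is $\Phi$, and \eqref{eq:BS} is the statement that $\Phi_R''(0)\to\Phi''(0)$.

Cauchy's estimates give the bound on the cumulants. Hence the cumulants of $Z_R$ satisfy
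\[
 |\kappa_n|\le n!\,A^{2-n},\qquad n\ge3,
\]
with $A=c\sqrt R$. We now use the theorem of Statulevi\v cius \cite[Lemma 2.3 and Corollary 2.1]{SS}. It says that if a variable with mean $0$ and variance $1$ satisfies these bounds with $A$ large, then it satisfies \eqref{eq:BE} and \eqref{eq:Cramer} with $A$ in place of $\sqrt R$ and with absolute constants. This proves (i).

\subsection{Proof of Lemma~\ref{lem:cluster}}
We use the notation of Section~\ref{sec:loc}. Let $k_0\ge10$ be large, and consider all squares of generations $k_0\le k\le n$. For $Q$ of generation $k$ put
\[
 Y_Q=\sum_{a\in S\cap Q}X_a^{k_0}\quad(k=k_0),\qquad Y_Q=\sum_{a\in S\cap Q}(X_a^k-X_a^{k-1})\quad(k>k_0).
\]
Then $\sum_QY_Q=X^n(\Gamma)$. Write $Q\leftrightarrow Q'$ if $Q^*\cap Q'^*\ne\emptyset$; this includes the case $Q=Q'$. Connected sets of squares are understood with respect to this relation.

\medskip\noindent{\bf The weights.}
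For a set $P$ of squares let $w(P)=\E\prod_{Q\in P}(e^{\lambda Y_Q}-1)$. We apply H\"older's inequality with exponent $k^2$ for each class of generation $k$, and independence within the classes. This gives
\[
 |w(P)|\le\prod_{Q\in P}\eps_Q,\qquad\eps_Q=\|e^{\lambda Y_Q}-1\|_{L^{k^2}(\Pro)}.
\]
Let $|\lambda|\le1$. If $k>k_0$ then $|e^{\lambda Y_Q}-1|^{k^2}\le e^{k^2Z_Q}-1$, so $\eps_Q\le\exp(-c4^k/k^2)$ by \eqref{eq:key}. If $k=k_0$ then $|e^{\lambda Y_Q}-1|\le|\lambda|e^{W_Q}$, so $\eps_Q\le C(k_0)|\lambda|$ by \eqref{eq:WQ}.

Put $b_Q=2^{-k}$ and $d_Q=\sum_{Q'\leftrightarrow Q}b_{Q'}$. The square $Q$ has $O(1)$ neighbours in each generation $l>k$. It has $O(2^k)$ neighbours in each generation $l\le k$, because each of these contains a point of $S$ within distance $C2^k$ of $Q$. So $d_Q\le C2^k$, with $C$ independent of $k_0$. Choosing first $k_0$ large and then $\lambda_0\le1$ small, we obtain
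\[
 \eps_Qe^{2d_Q}\le b_Q/2\qquad\text{for all }Q\text{ and }|\lambda|<\lambda_0.
\]
We claim that
\begin{equation}\label{eq:tree}
 \sum_{\substack{P\ni Q\\P\text{ connected}}}\ \prod_{Q'\in P}\eps_{Q'}e^{d_{Q'}}\le b_Q/2.
\end{equation}
Let $F_r(Q)$ be the part of this sum with $\#P\le r$, so that $F_0=0$. Every component of $P\setminus\{Q\}$ contains a neighbour of $Q$. By induction on $r$,
\[
 F_{r+1}(Q)\le\eps_Qe^{d_Q}\prod_{Q'\leftrightarrow Q}\big(1+F_r(Q')\big)\le\eps_Qe^{2d_Q}\le b_Q/2,
\]
which proves the claim.

\medskip\noindent{\bf The induction.}
For a set $\cF$ of squares let
\[
 \Xi(\cF)=\E\prod_{Q\in\cF}e^{\lambda Y_Q}=\sum_{P\subset\cF}w(P).
\]
We show by induction on $\#\cF$ that $\Xi(\cF)\neq0$ and that
\begin{equation}\label{eq:ratio}
 \Big|\frac{\Xi(\cF)}{\Xi(\cF\setminus\{Q\})}-1\Big|\le\frac{b_Q}2\qquad\text{for }Q\in\cF.
\end{equation}
Let $\overline P$ be the set of all neighbours of squares in $P$. We sort the subsets of $\cF$ that contain $Q$ according to the component of $Q$. By independence,
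\[
 \Xi(\cF)-\Xi(\cF\setminus\{Q\})=\sum_{\substack{Q\in P\subset\cF\\P\text{ connected}}}w(P)\,\Xi(\cF\setminus\overline P).
\]
Removing squares one at a time and using the induction hypothesis, we get
\[
 |\Xi(\cF\setminus\overline P)|\le|\Xi(\cF\setminus\{Q\})|\prod_{Q'\in\overline P}e^{b_{Q'}}\le|\Xi(\cF\setminus\{Q\})|\prod_{Q'\in P}e^{d_{Q'}}.
\]
Now \eqref{eq:tree} yields \eqref{eq:ratio}.

Adding the principal logarithms of the ratios in \eqref{eq:ratio}, we find an analytic logarithm of $\E[e^{\lambda X^n(\Gamma)}]$. It vanishes at $0$ and has modulus at most $\sum_Qb_Q\le\#S\le CN$. As $n\to\infty$, these expectations converge to $\E[e^{\lambda X(\Gamma)}]$. Indeed $X^n(\Gamma)\to X(\Gamma)$ almost surely, and $\E[e^{2|X^n(\Gamma)|}]$ stays bounded by Lemma~\ref{lem:loc} and \eqref{eq:apriori}. Montel's theorem completes the proof.\qed

\section{Large values of $\lambda$}\label{sec:large}
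This section is devoted to the following asymptotic.

\begin{lemma}\label{lem:cubic}
Let $\Gamma$ be non-overlapping and $J=\int\theta^{3/2}\,d\cH^1$. If $h\to\infty$ and $T=R/h\to\infty$, then
\[
 \log\E[e^{h^2X(R\Gamma)}]=\Big(\frac{2\sqrt\pi}3J+o(1)\Big)Th^4.
\]
\end{lemma}

We orient the graphs of $\Gamma$ so that their coefficients are positive. Fix $0<\eta\le\frac12$, put $K=C_1/\eta$ with $C_1=C_1(\Gamma)$ large, and fix an integer $L\ge K$. In this section $c,C$ depend only on $\Gamma$, while the terms $O(\cdot)$ and $o(\cdot)$ may also depend on $\eta$ and $L$. We shall let $h,T\to\infty$, then $L\to\infty$, and then $\eta\to0$.

\subsection{Reduction to line integrals}
Apply Lemma~\ref{lem:flat} to $T\Gamma$, and let $\theta_j$ be the coefficient of $\gamma_j$. There are at most $CT/L$ indices $j$, the $\theta_j$ take finitely many values, and
\begin{equation}\label{eq:J}
 0\le TJ-\sum_jL\theta_j^{3/2}\le CKT/L.
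\end{equation}
Put
\[
 \ell=Lh,\qquad b_j=\tfrac12\sqrt{\pi\theta_j}.
\]
List the ends of the $\gamma_j$ and of the leftover unit arcs, and multiply them by $h$. This gives at most $CKT/L$ points $a$, and for $\rho\ge1$ a disc of radius $\rho h$ contains at most $C\rho$ of them. Let $\cE_\rho=\sum_aB_{\rho h}(f,a)$. We always take $\rho\ge\rho_0$, where $\rho_0=\rho_0(\Gamma)$ is large.

When dealing with the index $j$ we use Euclidean coordinates $x+iy$ in which $h\sigma_j=[0,\ell]$. Put
\[
 H_j(y)=[0,\ell]+iy,\qquad u_j(y)=\int_{H_j(y)}\log|\wh f|\,|dz|.
\]
The function $u_j$ is locally absolutely continuous, and $u_j'(y)=-X(H_j(y))$ for almost every $y$.

The arc $h\gamma_j$ lies in the strip $|y|\le\eta h$. It is a graph, and since $e_j$ is one of its tangents, the ordinate axis of this graph makes an angle at least $c$ with $[0,\ell]$. Draw the two lines parallel to that axis through the ends of $h\gamma_j$. For $\eta h<|y|\le Ch$, these lines, the arc $h\gamma_j$ and the horizontal line at height $y$ bound a Jordan domain $\Omega$. Its area is at most $(\ell+Ch)(|y|+\eta h)$. For almost every $y$ the argument principle gives
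\[
 X(\partial\Omega)=2\pi\,\#\{z\in\Omega\colon f(z)=0\}-2m(\Omega)\ge-2m(\Omega).
\]
The chain $\partial\Omega$ differs from $\sgn(y)(h\gamma_j-H_j(y))$ by at most four segments, each lying within $Ch$ of an end of $h\gamma_j$. By Lemma~\ref{lem:arc},
\[
 \sgn(y)\big(X(h\gamma_j)+u_j'(y)\big)\ge-2\ell(|y|+\eta h)-C\sum_aB_{\rho h}(f,a),
\]
where $a$ runs over the two ends. We average this over $-(b_j+\eta)h<y<-\eta h$, and separately over $\eta h<y<2\eta h$. Summing over $j$, and applying Lemma~\ref{lem:arc} to the leftover arcs, we obtain
\begin{align}
 X(R\Gamma)&\le\sum_j\theta_j\Big(\frac{u_j(-(b_j+\eta)h)-u_j(-\eta h)}{b_jh}+(b_j+4\eta)Lh^2\Big)+C\cE_\rho,\label{eq:up}\\
 X(R\Gamma)&\ge\sum_j\theta_j\Big(\frac{u_j(\eta h)-u_j(2\eta h)}{\eta h}-5\eta Lh^2\Big)-C\cE_\rho.\label{eq:down}
\end{align}
The constant $C$ does not depend on $\rho$.

\subsection{The upper bound}
By \eqref{eq:up} and \eqref{eq:J},
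\[
 h^2X(R\Gamma)\le\Big(\frac{\sqrt\pi}2J+C\eta\Big)Th^4+A_1+A_2+A_3,
\]
where $A_3=Ch^2\cE_\rho$ and
\[
 A_1=\sum_j\frac{\theta_jh}{b_j}\int_{H_j(-\eta h)}\log^-|\wh f|\,|dz|,\qquad A_2=CLh^2\sum_j\log^+\max_{H_j(-(b_j+\eta)h)}|\wh f|.
\]
We separate these non-negative terms by H\"older's inequality, with exponents $1+\eta$, $p$ and $p$, where $p=2(1+\eta)/\eta$. Lemma~\ref{lem:large} gives
\[
 \log\E[e^{pA_2}]=O(Th^2\log h).
\]
Lemma~\ref{lem:crude} at the scale $\rho h$, with $\rho$ a large multiple of $p$ and $n=C\rho$, gives
\[
 \log\E[e^{pA_3}]\le Cp^4KTh^4/L.
\]

For $A_1$, put $n_j=\lceil(1+\eta)^2\theta_jLh^2/(2b_j)\rceil$ and $d_j=\ell/n_j$. For $0\le s\le1$ consider the rows $z_{j,k}(s)=(k+s)d_j-i\eta h$, $0\le k<n_j$. With $q=2/(1+\eta)<2$ we have
\[
 (1+\eta)A_1\le\int_0^1q\sum_{j,k}\log^-|\wh f(z_{j,k}(s))|\,ds.
\]
The spacings are comparable to $1/h$, and the rows are at least $(K-1)h$ apart. So Lemma~\ref{lem:rows} applies with $Ch$ in place of $h$. Using Jensen's inequality in $s$ we get
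\begin{align*}
 \log\E[e^{(1+\eta)A_1}]&\le\sum_j\frac{\pi^2n_j^3}{6\ell^2}+O(Th^2\log h)\\
 &=(1+\eta)^6h^4\sum_jL\,\frac{\pi^2\theta_j^3}{48b_j^3}+o(Th^4).
\end{align*}
Now $\pi^2\theta_j^3/(48b_j^3)=\frac16\sqrt\pi\,\theta_j^{3/2}$ and $\frac12+\frac16=\frac23$. Therefore
\[
 \limsup\frac{\log\E[e^{h^2X(R\Gamma)}]}{Th^4}\le\frac{2\sqrt\pi}3J+C\eta+\frac{Cp^4K}L,
\]
which gives the upper bound in Lemma~\ref{lem:cubic}.

\subsection{The lower bound}
We tilt the law of $f$ so that $|\wh f|$ is about $e^{-b_j^2h^2}$ on $H_j(2\eta h)$. Let $\nu_j$ be $e^{2b_j^2h^2}$ times the length measure on this segment, and let $\nu=\sum_j\nu_j$. The quadratic forms $\int|\wh g|^2d\nu_j$ define positive trace class operators $\mathsf M_j$ on the Fock space. Let $\mathsf M=\sum_j\mathsf M_j$ have eigenvalues $\mu_n$ and orthonormal eigenbasis $(g_n)$, and put $\cD=\log\det(1+\mathsf M)$.

The coefficients of $f$ in the basis $(g_n)$ are independent standard complex Gaussians. So $\exp(\cD-\int|\wh f|^2d\nu)$ is a probability density, and we write $\widetilde\E$ for the corresponding expectation. The density is at most $e^\cD$, so Jensen's inequality gives
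\begin{equation}\label{eq:Jensen}
 \log\E[e^{h^2X(R\Gamma)}]\ge h^2\,\widetilde\E[X(R\Gamma)]-\cD.
\end{equation}
Under the new law $\wh f(z)$ is a centred complex Gaussian with variance $v(z)=\sum_n|\wh g_n(z)|^2/(1+\mu_n)$. In particular $\widetilde\E\log|\wh f(z)|$ equals $\frac12\log v(z)$ plus an absolute constant. We also have
\begin{equation}\label{eq:v}
 v\le1,\qquad\int v\,d\nu=\sum_n\frac{\mu_n}{1+\mu_n}\le\cD,\qquad v(z)\ge\frac{|\wh g(z)|^2}{\|g\|^2+\int|\wh g|^2d\nu}.
\end{equation}
The last inequality holds for every $g\ne0$ in the Fock space, by Cauchy--Schwarz.

\medskip\noindent{\bf Estimating $\cD$.}
On positive operators, $\log\det(1+\cdot)$ is subadditive and is $1$-Lipschitz in the trace norm. The non-zero eigenvalues of $\mathsf M_j$ are those of $e^{2b_j^2h^2}\mathsf G$, where $\mathsf G$ has kernel $e^{-(x-x')^2/2}$ on $L^2[0,\ell]$. Let $\ell'=(L+K)h$, and let $\mathsf G'$ have kernel $\sum_{k\in\Z}e^{-(x-x'+k\ell')^2/2}$ on $L^2[0,\ell']$. The eigenvalues of $\mathsf G'$ are $\sqrt{2\pi}e^{-\xi^2/2}$, $\xi\in\frac{2\pi}{\ell'}\Z$, and they dominate those of its compression to $L^2[0,\ell]$.

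The identity
\[
 e^{-(x-x')^2/2}=\sqrt{2/\pi}\int_\R e^{-(x-t)^2}e^{-(x'-t)^2}\,dt
\]
writes each term of the periodic kernel as an integral of rank one kernels. For $k\ne0$ the intervals $[0,\ell]$ and $[0,\ell]-k\ell'$ are at least $|k|Kh$ apart. So the $k$-th term has trace norm at most $C\ell^2e^{-k^2K^2h^2/4}$ on $L^2[0,\ell]$. Since $K$ is large, these terms contribute $o(1)$ even after multiplication by $e^{2b_j^2h^2}$. Hence
\begin{align*}
 \log\det(1+\mathsf M_j)&\le\sum_\xi\log\big(1+\sqrt{2\pi}\,e^{2b_j^2h^2-\xi^2/2}\big)+o(1)\\
 &\sim\frac{\ell'}{2\pi}\int_\R\Big(2b_j^2h^2-\frac{\xi^2}2\Big)_+d\xi=\frac{8b_j^3}{3\pi}(L+K)h^4.
\end{align*}
As $8b_j^3/(3\pi)=\frac13\sqrt\pi\,\theta_j^{3/2}$, we conclude that
\begin{equation}\label{eq:D}
 \cD\le\Big(\frac{\sqrt\pi}3J+\frac{CK}L+o(1)\Big)Th^4.
\end{equation}

\medskip\noindent{\bf Estimating $v$.}
On $H_j(2\eta h)$ we use the inequality $\log v\le-2b_j^2h^2+3\log h+h^{-3}e^{2b_j^2h^2}v$. By \eqref{eq:v} and \eqref{eq:D} it gives
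\begin{equation}\label{eq:trough}
 \sum_j\theta_j\widetilde\E[u_j(2\eta h)]\le-\sum_j\theta_jb_j^2Lh^3+O(Th\log h).
\end{equation}

Next take $z=x_0+i\eta h\in H_j(\eta h)$ and put $y_0=2\eta h-b_jh/\sqrt{1-\eta}$. Translating and rotating the function $e^{(1/2-\eta)z^2}$ in the Fock space, we find $g$ with $\|g\|=O(1)$ and
\[
 |\wh g(x+iy)|=\exp\big(-\eta(x-x_0)^2-(1-\eta)(y-y_0)^2\big).
\]
The choice of $y_0$ gives $\int|\wh g|^2d\nu_j=O(1)$. The rest of $\nu$ lies at distance at least $Kh/2$ from $x_0+iy_0$, and $\nu$ gives mass at most $e^{Ch^2}$ to each unit disc. So the rest contributes $O(e^{Ch^2-\eta K^2h^2/4})=O(1)$ to $\int|\wh g|^2d\nu$. By \eqref{eq:v},
\[
 \tfrac12\log v(z)\ge-\big(b_j-\eta\sqrt{1-\eta}\big)^2h^2-O(1)\ge\big(-b_j^2+2b_j\eta-C\eta^2\big)h^2-O(1).
\]
We combine this with \eqref{eq:trough} and \eqref{eq:J}, and note that $2b_j\theta_j=\sqrt\pi\,\theta_j^{3/2}$. We get
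\begin{equation}\label{eq:gain}
 \sum_j\theta_j\,\widetilde\E\Big[\frac{u_j(\eta h)-u_j(2\eta h)}{\eta h}\Big]\ge\Big(\sqrt\pi J-C\eta-\frac{CK}L-o(1)\Big)Th^2.
\end{equation}

\medskip\noindent{\bf The error term.}
Take $\rho=\rho_0$. Applying \eqref{eq:v} to translates of the constant function shows that $v\ge e^{-Ch^2}$ everywhere. So $\widetilde\E\log^-|\wh f(a)|\le Ch^2$. From \eqref{eq:submean} and $v\le1$ we get $\widetilde\E\max_{D(a,7\rho h)}|\wh f|^2\le Ch^2$. Hence $\widetilde\E[B_{\rho h}(f,a)]\le Ch^2$, and $\widetilde\E[\cE_\rho]\le CKTh^2/L$.

Inserting this bound, \eqref{eq:down}, \eqref{eq:gain} and \eqref{eq:D} into \eqref{eq:Jensen}, we arrive at
\[
 \liminf\frac{\log\E[e^{h^2X(R\Gamma)}]}{Th^4}\ge\sqrt\pi J-\frac{\sqrt\pi}3J-C\eta-\frac{CK}L.
\]
This proves Lemma~\ref{lem:cubic}.\qed

\section{The moment generating function and the tails}
We now prove the remaining assertions of Theorem~\ref{thm:main}. Replacing $\Gamma$ by $-\Gamma$ does not change $\theta$, so it suffices to treat $\lambda>0$ and the upper tail.

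\subsection{Proof of \eqref{eq:Lambda} and part (ii)}
Given $\lambda_n\to\infty$, choose $R_n\ge\lambda_n$ with $|\Lambda_{R_n}(\lambda_n)-\Lambda(\lambda_n)|\le1$. Lemma~\ref{lem:cubic} for $\Gamma=[0,1]$ and $h=\sqrt{\lambda_n}$ gives the second half of \eqref{eq:Lambda}. By dominated convergence, every non-zero chain satisfies $\Phi(\lambda)\sim\frac23\sqrt\pi J\lambda^{3/2}$ as $\lambda\to\infty$, where $J=\int\theta^{3/2}d\cH^1$. Also $\Phi(\lambda)\sim\frac12\Phi''(0)\lambda^2$ as $\lambda\to0$. Taking Legendre transforms gives \eqref{eq:rate}. In particular the convex functions $\Phi$ and $\Phi^*$ are finite, continuous and positive away from $0$.

In (ii) we may pass to a subsequence and assume that $\lambda(R)$ has a limit in $[0,\infty]$. If the limit is $0$, we use (i) and $\Phi_R(0)=\Phi_R'(0)=0$. If it is finite and positive, we use \eqref{eq:limit}. If it is infinite, we use Lemma~\ref{lem:cubic} with $h=\sqrt\lambda=o(R)$.

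\subsection{Proof of part (iii)}
Again we may assume that $x=t/R$ has a limit in $[0,\infty]$. We use the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} in the following form. Suppose that $s_R\to\infty$ and that $s_R^{-1}\log\E[e^{\mu s_RY_R}]\to F(\mu)$ for all real $\mu$, where $F$ is finite and differentiable. Then $Y_R$ obeys the large deviation principle with speed $s_R$ and rate function $F^*$.

Take $Y_R=\oD_R/t$. If $x\to0$, then by (ii) the hypothesis holds with $s_R=Rx^2$ and $F(\mu)=\frac12\Phi''(0)\mu^2$. If $x\to\infty$, it holds with $s_R=Rx^3$ and $F(\mu)=\frac23\sqrt\pi J|\mu|^{3/2}$, because $\mu x^2=o(R^2)$. In both cases \eqref{eq:rate} gives
\[
 \log\Pro[\oD_R\ge t]\sim-s_RF^*(1)\sim-R\,\Phi^*(x).
\]

Suppose finally that $x\to x_0\in(0,\infty)$. The upper bound follows from \eqref{eq:limit} and Chebyshev's inequality. We have not shown that $\Phi$ is differentiable everywhere, so for the lower bound we tilt the independent variables of Lemma~\ref{lem:indep}.

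Choose $\lambda_1\ge1$ with $\Phi(\lambda_1)>\lambda_1(x_0+3)+1$. Let $0<\eps<1$ and $y=x_0+3\eps$. Fix $p$ large, and fix an integer $L\ge L_0(p)$. For large $R$, Lemma~\ref{lem:indep} and \eqref{eq:limit} give $|\Psi-\Phi|\le\eps$ on $[-\lambda_1,\lambda_1]$. The function $\lambda y-\Psi(\lambda)$ vanishes at $0$ and is negative at $\pm\lambda_1$. So $\Psi'(\lambda_*)=y$ for some $\lambda_*$ with $|\lambda_*|<\lambda_1$.

Under the law with density proportional to $e^{\lambda_*U}$, the $U_j$ remain independent and $U$ has mean $yR$. By \eqref{eq:indep} its variance is $O(R)$. So for large $R$ the event $|U-yR|<\eps R$ has probability at least $\frac12$ under this law. Undoing the tilt gives
\begin{align*}
 \Pro\big[|U-yR|<\eps R\big]&\ge\tfrac12\exp\big(-R(\lambda_*y-\Psi(\lambda_*)+\lambda_1\eps)\big)\\
 &\ge\tfrac12\exp\big(-R(\Phi^*(y)+(1+\lambda_1)\eps)\big).
\end{align*}
On the other hand, \eqref{eq:indep} gives $\Pro[|\oD_R-U|>\eps R]\le e^{(C-p\eps)R}$ with $C$ independent of $p$. This is negligible in comparison once $p$ is large. Since $t\le(x_0+\eps)R$ for large $R$, we conclude that
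\[
 \liminf_{R\to\infty}\frac1R\log\Pro[\oD_R\ge t]\ge-\Phi^*(x_0+3\eps)-(1+\lambda_1)\eps.
\]
Letting $\eps\to0$ proves (iii), and with it Theorem~\ref{thm:main}.\qed

\end{document}
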